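\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\faw}{\textup{FAW}}
\newcommand{\tO}{\widetilde O}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title[Accelerated Random Walk Estimation]{Accelerated Random Walk Estimation with Local Filling for Expansion and Bipartiteness Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how the query complexity of expansion testing depends on the spectral gap. Our tool is \faw, an estimator of the $t$-step transition probabilities of the random walk on an undirected graph. It resolves degree-normalized probabilities of order $\delta$ with $\tO(\sqrt{t/\delta})$ queries, and this square root dependence on $t$ is optimal. For graphs of bounded degree on $n$ vertices, it yields a tester that accepts graphs of conductance $\phi$ and rejects graphs that are $\epsilon$-far from conductance $\Omega(\phi^2/\log n)$ with $\tO(\sqrt{n/\epsilon})$ queries, whatever the value of $\phi$. Earlier testers use $\tO(\sqrt n\,\phi^{-2}\epsilon^{-1})$ queries, and the tester based on quantum fast-forwarding uses $\tO(\sqrt n\,\phi^{-1}\epsilon^{-1})$. This answers a question of \citet{apers2020}. When the promise is stated in terms of the spectral gap, we prove a lower bound that matches up to logarithmic factors. We also obtain a one-sided bipartiteness tester with $\tO(\sqrt n/\epsilon)$ queries.
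\end{abstract}

\maketitle

\section{Introduction}

Large graphs can often be accessed only by asking for the neighbors of one vertex at a time. Property testing studies what can be decided with far fewer such queries than there are vertices \citep{gr2002}. Two of its basic problems are bipartiteness \citep{gr1999} and expansion \citep{gr2011}. For graphs of bounded degree, both are solved by running about $\sqrt n$ random walks and looking for collisions, and both require $\Omega(\sqrt n)$ queries \citep{gr2002}.

The dependence on the other parameters is less well understood. \citet{cs2010}, \citet{ks2011} and \citet{ns2010} proved that collisions separate graphs of conductance $\phi$ from graphs that are $\epsilon$-far from conductance $\Omega(\mu\phi^2)$, with $\tO(n^{1/2+\mu}\phi^{-2}\epsilon^{-1})$ queries in the best of these analyses. The factor $\phi^{-2}$ is the length of the walks. Quantum algorithms improve the dependence on $n$ \citep{acl2011}, reduce $\phi^{-2}$ to $\phi^{-1}$ by fast-forwarding the walks \citep{as2019}, or do both \citep{apers2020}. The last paper asks whether a classical tester can reach $\tO(\sqrt n\,\phi^{-1})$.

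The underlying task is to estimate a small transition probability. Bidirectional methods do so by combining a deterministic computation around one endpoint with random walks from the other \citep{lbg2015}. For walks of fixed length $t$ and probabilities of order $\delta$, the method of \citet{bl2015} costs $\tO(t^{3/2}/\sqrt\delta)$ on sparse graphs. For PageRank, where the length is geometric, recent work improves the dependence of the deterministic part on the mean length \citep{cwy2026,lxyz2026}. It is also known that letting each vertex retain a bounded amount of mass keeps a diffusion on a set of small volume \citep{fwy2020}.

We introduce Fill-and-Walk (\faw), a bidirectional estimator whose deterministic part is the filling scheme of \citet{co1960} and \citet{rost1971}. The volume that this part explores does not depend on $t$. It leaves mass behind at many different times, and a single walk from the other endpoint collects a sample for all of them. We show that the resulting correlations cost only a logarithm in the variance. Balancing the two parts gives $\tO(\sqrt{t/\delta})$ queries.

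A second ingredient concerns graphs that are far from expanders. \citet{cs2010} showed that a graph that is $\epsilon$-far from conductance $\psi$ has a sparse cut with $\Omega(\epsilon n)$ vertices on each side. We improve this to $\Omega(\epsilon n/\psi)$, unless the graph has many connected components. The two ingredients together remove $\phi$ from the query complexity. They also show that the problem goes beyond connectivity testing only when $\epsilon=O(\psi)$. At $\epsilon\asymp\psi\asymp\phi^2/\log n$, we use $\tO(\sqrt n\,\phi^{-1})$ queries, which is the bound asked for by \citet{apers2020} with no hidden factor in $\epsilon$. The earlier classical bound at this point is $\tO(\sqrt n\,\phi^{-4})$.

Applying \faw\ to the double cover of the graph gives a bipartiteness tester. The tester of \citet{gr1999} makes $\sqrt n\,\mathrm{poly}(\log n/\epsilon)$ queries. \citet{fr2026} recently gave a sharper analysis of it, and \citet{yoshida2026} obtained tolerant testers. We reach $\tO(\sqrt n/\epsilon)$, and we know of no earlier bound of order $\sqrt n$ that is linear in $1/\epsilon$.

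\section{Model}

Each vertex $x$ of a finite graph has $w(x)\ge1$ ports. Each port leads to a vertex, possibly $x$ itself, and there are as many ports from $x$ to $y$ as from $y$ to $x$. A query returns either $w(x)$ or the endpoint of a given port. The random walk follows a uniform port at each step, and its transition matrix is $P$. The normalized kernel
\[
k_t(u,v)=P^t(u,v)/w(v)
\]
is symmetric in $u$ and $v$. Running times count arithmetic operations, dictionary operations and random draws at unit cost.

For the testing problems, $G=(V,E)$ is a simple graph on $V=\{1,\dots,n\}$ with degrees at most a constant $d\ge3$. We add loops so that $w\equiv2d$. Then $P=I-L/(2d)$, where $L$ is the Laplacian, so $P$ is symmetric and positive semi-definite. The spectral gap $\lambda(G)$ is one minus the second largest eigenvalue of $P$. If $\partial X$ is the set of edges leaving $X$, the conductance is
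\[
\phi(G)=\min_{0<|X|\le n/2}\frac{|\partial X|}{d|X|},
\]
and Cheeger's inequality reads $\phi(G)^2/8\le\lambda(G)\le\phi(G)$. Vertex expansion is within a factor $d$ of the conductance.

The graph is \emph{$\epsilon$-far} from a property if at least $\epsilon dn$ edge insertions and deletions are needed to reach a graph with this property and degrees at most $d$. We may assume that $\epsilon\ge1/(dn)$ and that $n$ exceeds a large constant. A tester must answer correctly with probability at least $2/3$. Constants may depend on $d$, and $\tO$ hides logarithmic factors.

\section{Algorithm}

This section describes \faw. We derive it from an identity for $k_t$, bound its variance, and then choose its two parameters.

\subsection{Problem derivation}

Start with the unit mass $m_0=\one_u$, viewed as a row vector. At each time $s$, remove a part $\nu_s$ with $0\le\nu_s\le m_s$, and let the rest move on: $m_{s+1}=(m_s-\nu_s)P$. By induction,
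\[
\one_uP^t=(m_t-\nu_t)+\sum_{s=0}^t\nu_sP^{t-s}.
\]
Evaluating at $v$ and using the symmetry of the kernel gives
\begin{equation}\label{eq:identity}
k_t(u,v)=\frac{(m_t-\nu_t)(v)}{w(v)}+\EE[Y],\qquad
Y=\sum_{s=0}^t\frac{\nu_s(X_{t-s})}{w(X_{t-s})},
\end{equation}
where $X_0,\dots,X_t$ is a random walk from $v$.

Any choice of $\nu$ thus yields an unbiased estimator. We give each vertex $y$ a total capacity $w(y)/Q$, and let it keep the mass that it receives until it is full. Only full vertices pass mass on. Since the total mass is one, they have at most $Q$ ports altogether.

\subsection{Formal algorithm}

\begin{algorithm}[h]
\caption{Fill-and-Walk$(u,v,t,Q,\rho)$}\label{algo:faw}
\begin{algorithmic}
\STATE $m_0=\one_u$
\FOR{$s=0,\dots,t$}
\STATE $\nu_s(y)=\min\big\{m_s(y),\ w(y)/Q-\sum_{r<s}\nu_r(y)\big\}$ for all $y$ with $m_s(y)>0$, and $0$ elsewhere
\STATE $m_{s+1}=(m_s-\nu_s)P$
\ENDFOR
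\STATE Draw $N$ from the Poisson distribution of mean $\rho$
\STATE Run $N$ independent walks from $v$, and compute their values $Y_1,\dots,Y_N$ by Equation~\eqref{eq:identity}
\STATE \textbf{return} $Z=(m_t-\nu_t)(v)/w(v)+\rho^{-1}\sum_{i=1}^NY_i$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:faw}
For $t\ge1$, $Q\ge8$ and $\rho>0$, the output of Algorithm~\ref{algo:faw} satisfies $Z\ge0$ and
\[
\EE[Z]=k_t(u,v),\qquad \operatorname{Var}(Z)\le\frac{11\ln Q}{\rho Q}\,k_t(u,v).
\]
In expectation, the algorithm makes $O(Q+\rho t)$ queries and takes time $O(t(Q+\rho))$.
\end{theorem}

The variance bound does not involve $t$ or the size of the graph. Each of the $t+1$ terms of $Y$ can be as large as $1/Q$, so bounding them separately would lose a factor $t$ in place of $\ln Q$.

The idea of the proof is that the second moment of $Y$ is controlled by the largest amount that a walk can expect to collect in the future. The capacity constraint bounds this amount by a maximal function of the heat kernel, to which the inequality of \citet{stein1961} and \citet{rota1962} applies. Appendix~\ref{app:variance} gives the full proof.

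\subsection{Choice of parameters}

Given $\delta\in(0,1]$, take $\rho=11\ln Q/(\delta Q)$. The choice $Q=8\sqrt{t/\delta}$ balances the queries of the two parts, and the choice $Q=8/\sqrt\delta$ balances their running times.

\begin{corollary}\label{cor:faw}
A nonnegative unbiased estimate of $k_t(u,v)$ with variance at most $\delta\,k_t(u,v)$ can be obtained with $O(\sqrt{t/\delta}\,\ln(2t/\delta))$ expected queries. Alternatively, it can be obtained in expected time $O(t\,\delta^{-1/2}\ln(2/\delta))$.
\end{corollary}

By Chebyshev's inequality, the relative error is at most $\xi$ with probability $0.9$ as soon as $k_t(u,v)\ge10\delta/\xi^2$. The first choice saves queries but not computation, as its running time is $t$ times its number of queries, up to logarithms.

\section{Performances}

\subsection{Graphs that are far from expanders}

A sparse set $A$ can be repaired by cutting it into connected pieces of about $1/\psi$ vertices and attaching each piece to the rest of the graph. This takes about $\psi|A|$ modifications, which leads to the following statement.

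\begin{theorem}\label{thm:structure}
There are constants $\psi_0,c_1,C_1>0$ with the following property. If $\psi\le\psi_0$ and $G$ is $\epsilon$-far from having conductance at least $\psi$, then one of the following holds:
\begin{enumerate}
\item[(a)] $G$ is disconnected and has at least $c_1\epsilon n$ components;
\item[(b)] $\psi>2/(dn)$, and some set $A$ satisfies $c_1\epsilon n/\psi\le|A|\le n/2$ and $|\partial A|\le C_1\psi|A|$.
\end{enumerate}
\end{theorem}

Appendix~\ref{app:structure} contains the proof. Case (b) is impossible when $\epsilon>\psi/(2c_1)$, and case (a) can be detected with $\tO(1/\epsilon)$ queries.

\subsection{Expansion testing}

\begin{theorem}\label{thm:expansion}
There is a constant $c>0$ such that the following holds for all $\lambda,\mu,\epsilon\in(0,1]$. There is a tester that accepts $G$ if $\lambda(G)\ge\lambda$, rejects $G$ if it is $\epsilon$-far from having conductance at least $\psi=c\mu\lambda$, and makes
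\[
\tO\big(n^{\mu}\sqrt{n/\epsilon}\big)
\]
queries. With another choice of $Q$, the tester runs in time $\tO\big(n^\mu\sqrt{n/(\epsilon\lambda)}\big)$.
\end{theorem}

The tester uses \faw\ to look for a vertex whose return probability is too large at time $t\approx\ln n/\lambda$. If the sparse set has $k$ vertices, it needs about $n/k$ starting points, and each one costs about $\sqrt{tk}$ queries. Theorem~\ref{thm:structure} gives $k=\Omega(\epsilon n/\psi)$, and $\lambda$ then cancels. Appendix~\ref{app:expansion} has the details. Taking $\lambda=\phi^2/8$ and $\mu=1/\ln n$ gives the usual formulation.

\begin{corollary}\label{cor:expansion}
Graphs of conductance at least $\phi$ can be distinguished from graphs that are $\epsilon$-far from conductance $\Omega(\phi^2/\log n)$ with $\tO(\sqrt{n/\epsilon})$ queries, or in time $\tO(\phi^{-1}\sqrt{n/\epsilon})$.
\end{corollary}

Table~\ref{tab:costs} compares these bounds with earlier ones. The quantum tester of \citet{apers2020} keeps the better dependence on $n$.

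\begin{table}[h]
\centering
\begin{tabular}{l|c|c}
Tester & Queries & Queries at $\epsilon\asymp\phi^2/\log n$\\ \hline
Collision counting & $\sqrt n\,\phi^{-2}\epsilon^{-1}$ & $\sqrt n\,\phi^{-4}$\\
Quantum fast-forwarding \citep{as2019} & $\sqrt n\,\phi^{-1}\epsilon^{-1}$ & $\sqrt n\,\phi^{-3}$\\
\faw, tuned for time & $\sqrt n\,\phi^{-1}\epsilon^{-1/2}$ & $\sqrt n\,\phi^{-2}$\\
\faw, tuned for queries & $\sqrt n\,\epsilon^{-1/2}$ & $\sqrt n\,\phi^{-1}$
\end{tabular}
\caption{Upper bounds for expansion testing, up to logarithmic factors.}\label{tab:costs}
\end{table}

\subsection{Bipartiteness testing}

\begin{theorem}\label{thm:bipartite}
There is a tester that always accepts bipartite graphs, rejects graphs that are $\epsilon$-far from bipartite with probability at least $2/3$, and makes $\tO(\sqrt n/\epsilon)$ queries.
\end{theorem}

The proof, in Appendix~\ref{app:bipartite}, bounds the distance to bipartiteness by a sum over time scales. For a graph that is $\epsilon$-far, it finds a scale $t$ at which the even and odd parts of the walk have average overlap at least $\epsilon\sqrt t$, up to logarithms. This factor $\sqrt t$ cancels the one in the cost of \faw.

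\subsection{Comparison to lower bounds}

\begin{theorem}\label{thm:lower}
Let $d\ge4$. There is a constant $c'>0$ such that the following holds.
\begin{enumerate}
\item[(i)] For every $\lambda\le c'$, there is an integer $B=\Theta(1/\lambda)$ with the following property. If $2B$ divides $n$, $\psi\le\lambda$ and $1/n\le\epsilon\le c'\psi$, then distinguishing $\lambda(G)\ge\lambda$ from being $\epsilon$-far from conductance $\psi$ takes $\Omega\big(\sqrt{n\psi/(\epsilon\lambda)}\big)$ queries.
\item[(ii)] Let $n=BN$, where $B$ and $N$ are multiples of $12$ larger than $1/c'$. For some $t=\Theta(B\log n)$, estimating $P^t(u,u)\ge1/n$ within $25\%$ with probability $2/3$ takes $\Omega(\sqrt{nt/\log n})$ queries.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:lower}. Part (ii) shows that the query bound of Corollary~\ref{cor:faw} is optimal up to logarithms. Part (i) with $\psi=c\lambda/\ln n$ shows that the problem of Theorem~\ref{thm:expansion} with $\mu=1/\ln n$ has query complexity $\widetilde\Theta(\sqrt{n/\epsilon})$, for every $\lambda\le c'$ and every $\epsilon$ between $1/n$ and $c'\psi$.

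For the problem of Corollary~\ref{cor:expansion}, where the promise concerns the conductance, part (i) with $\lambda=\phi$ gives $\widetilde\Omega(\sqrt{\phi n/\epsilon})$. This is tight for constant $\phi$, and leaves a gap of $\phi^{-1/2}$ in general.

\section{Conclusion}

We showed that transition probabilities of undirected graphs can be estimated with a number of queries proportional to the square root of the length of the walk. With a sharper description of graphs that are far from expanders, this determines the query complexity of expansion testing under a spectral promise up to logarithmic factors. It also gives a bipartiteness tester whose cost is linear in $1/\epsilon$.

Three questions remain. We do not know whether the running time can be brought down to the number of queries. We do not know the exact dependence on $\phi$ under a conductance promise. Finally, we have no lower bound that matches the factor $1/\epsilon$ of Theorem~\ref{thm:bipartite}.

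\appendix

\section{Detailed variance proof}\label{app:variance}

We prove Theorem~\ref{thm:faw}. In this appendix, $\|f\|_p^p=\sum_xw(x)|f(x)|^p$. We first recall the maximal inequality, with the argument of \citet{rota1962}.

\begin{lemma}\label{lem:maximal}
If $h\ge0$, $p>1$ and $1/p+1/q=1$, then $\|\max_{0\le j\le t}P^jh\|_p\le2q\|h\|_p$.
\end{lemma}

\begin{proof}
Let $(\xi_j)$ be the walk started from the distribution proportional to $w$. By reversibility,
\[
M_j=P^jh(\xi_j)=\EE[h(\xi_0)\mid\xi_j,\xi_{j+1},\dots]
\]
is a backward martingale. Moreover $\EE[M_j\mid\xi_0]=P^{2j}h(\xi_0)$, so
\[
\max_{j\le t}P^{2j}h(\xi_0)\le\EE\big[\max_{j\le t}M_j\mid\xi_0\big].
\]
Jensen's and Doob's inequalities give $\|\max_{j\le t}P^{2j}h\|_p\le q\|h\|_p$. The odd powers are handled by applying this to $Ph$, whose norm is at most that of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faw}]
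Equation~\eqref{eq:identity} gives $\EE[Z]=k_t(u,v)$ and $\EE[Y]\le k_t(u,v)$. Since $N$ is Poisson, $\operatorname{Var}(Z)=\EE[Y^2]/\rho$.

Write $g_r=\nu_{t-r}/w$, so that $Y=\sum_{r=0}^tg_r(X_r)$. By the Markov property,
\begin{equation}\label{eq:second}
\EE[Y^2]\le2\sum_{r=0}^t\EE[g_r(X_r)U_r(X_r)],\qquad U_r=\sum_{j=0}^{t-r}P^jg_{r+j}.
\end{equation}
Let $g=\sum_rg_r$. The capacity constraint gives $g\le1/Q$, and conservation of mass gives $\|g\|_1\le1$. With $q=\ln Q\ge2$, this yields $\|g\|_q\le Q^{-1+1/q}=e/Q$.

Fix a vertex $y$ and let $h=\one_y/w(y)$. Then $\|h\|_p\le1$, and $P^j(y,z)=w(z)\,(P^jh)(z)$ by reversibility. H\"older's inequality and Lemma~\ref{lem:maximal} give
\[
U_r(y)=\sum_zw(z)\sum_{j=0}^{t-r}(P^jh)(z)\,g_{r+j}(z)\le\Big\|\max_{j\le t}P^jh\Big\|_p\|g\|_q\le\frac{2e\ln Q}{Q}.
\]
Equation~\eqref{eq:second} now gives $\EE[Y^2]\le4e(\ln Q/Q)\,\EE[Y]$, and $4e<11$.

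A vertex with $m_s(y)>\nu_s(y)$ has retained mass $w(y)/Q$, so these vertices have at most $Q$ ports in total. We query each such port once, together with the value of $w$ at its endpoint. Each $m_s$ is supported on at most $Q+1$ vertices and is computed in time $O(Q)$. Each walk takes $O(t)$ queries and operations.
\end{proof}

\section{Detailed structure proof}\label{app:structure}

We prove Theorem~\ref{thm:structure}. Let $c_0\le1/(2d)$ be a small constant, and set $\psi_0=c_0/2$, $s=\lfloor c_0/\psi\rfloor$ and $D=(d+1)s$. Then $s\ge2$ and $s\ge c_0/(2\psi)$. The constant $c_1\le1/2$ is chosen after $c_0$. Let $\kappa$ be the number of components of $G$ if it is disconnected, and $0$ otherwise. We assume that (a) fails, so that $\kappa<c_1\epsilon n$, and we prove (b).

We use two elementary operations.
\begin{itemize}
\item A connected graph with at least $s$ vertices can be partitioned into connected \emph{pieces} with sizes in $[s,D]$. To do so, root a spanning tree and repeatedly cut off a minimal subtree with at least $s$ vertices. Such a subtree has at most $ds$ vertices. Merge the remainder with an adjacent piece.
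\item To \emph{free} a leaf of a spanning tree of a connected set, delete all its edges other than its tree edge. The set stays connected, and the leaf can receive $d-1\ge2$ new edges. A single vertex counts as a leaf.
\end{itemize}

\smallskip\noindent\textbf{Connecting the graph.}
If $G$ is disconnected, free one leaf in each component and join these leaves by a path. We obtain a connected graph $G_1$ after at most $d\kappa<\epsilon dn/2$ modifications. As $\phi(G_1)\ge2/(dn)$, we must have $\psi>2/(dn)$. In particular $n\ge4s$.

\smallskip\noindent\textbf{Global repair.}
Partition $G_1$ into pieces and free two leaves in each. Take a graph $F$ on the set of pieces with degrees at most $3$ and edge expansion at least an absolute constant $h_0\le1$. Such graphs exist on any number of vertices. Realize the edges of $F$ between the freed leaves. This takes at most $(2d+2)n/s$ further modifications.

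Let $|X|\le n/2$, and let $b$ be the number of edges leaving $X$ in the new graph. At most $b$ pieces are split by $X$. If $b<|X|/(2D)$, then at least $|X|/(2D)$ pieces lie inside $X$, and at least as many lie outside. So at least $h_0|X|/(2D)$ edges of $F$ leave the set of inside pieces. Each of them leaves $X$ or touches a split piece, so there are at most $4b$ of them. In all cases $b\ge h_0|X|/(8D)$.

The new graph therefore has conductance at least $\psi$ if $c_0$ is small. Since $G$ is $\epsilon$-far, it follows that
\begin{equation}\label{eq:range}
\epsilon\le C_2\psi
\end{equation}
for a constant $C_2$ that depends only on $d$ and $c_0$.

\smallskip\noindent\textbf{Removing sparse sets.}
We return to $G$ and start from $A=\emptyset$ and $H=V$. As long as $|A|<n/4$ and some $X\subset H$ with $|X|\le|H|/2$ has fewer than $|X|/s$ edges to $H\setminus X$, we move $X$ from $H$ to $A$. Throughout, $|\partial A|\le|A|/s$ and $|A|\le5n/8$. Set $C_1=5/c_0$.

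If the process ends with $|A|\ge n/4$, the smaller of $A$ and $H$ has at least $n/4$ vertices. By Equation~\eqref{eq:range}, it satisfies (b) when $c_1\le1/(4C_2)$. If it ends with $c_1\epsilon n/\psi\le|A|<n/4$, then $A$ satisfies (b). In the remaining case, $|A|<c_1\epsilon n/\psi$, $|H|\ge3n/4$, and $G[H]$ has edge expansion at least $1/s$. We show that this contradicts the assumption on $G$.

\smallskip\noindent\textbf{Local repair.}
Delete the edges of $\partial A$. Partition each component of $G[A]$ into pieces, where a component with fewer than $s$ vertices forms one piece. Each component of $G[A]$ meets $\partial A$ or is a component of $G$. The number $\ell$ of pieces thus satisfies
\[
\ell\le2|A|/s+\kappa\le(4/c_0+1)\,c_1\epsilon n.
\]
Partition the connected graph $G[H]$ into pieces as well. There are at least $3n/(4D)$ of them, which is at least $\ell$ by Equation~\eqref{eq:range} if $c_1$ is small.

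Assign to each piece $R$ of $A$ a distinct piece $R'$ of $H$. Free a leaf $a$ of $R$, choose an edge $xy$ inside $R'$, and replace it by $xa$ and $ay$. Degrees remain at most $d$. The number of modifications is at most $|A|/s+(d+3)\ell$, which is less than $\epsilon dn$ if $c_1$ is small.

Consider a cut $(X,V\setminus X)$ with $b$ edges in the new graph. Name its sides so that $Y=X\cap H$ has at most $|H|/2$ vertices. Each edge of $G[H]$ that leaves $Y$ gives a distinct edge of the cut. There are thus at most $b$ such edges, and $|Y|\le sb$.

A piece $R$ of $A$ that meets $X$ falls into one of four cases: $R$ is split by $X$; its edge $xa$ is in the cut; $R'$ is split by $Y$; or $R'\subset Y$. Each case occurs for at most $b$ pieces, the last one because $|R'|\ge s$. Hence $|X|\le(s+4D)b$, and the new graph has conductance at least $1/(5dD)\ge\psi$. This is the required contradiction. \qed

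\section{Detailed expansion testing proof}\label{app:expansion}

We prove Theorem~\ref{thm:expansion}, with $c\le\min\{\psi_0,d/(16C_1)\}$. Set
\[
t=\lceil3\ln n/\lambda\rceil,\qquad\eta=n^{-\mu}/16.
\]
The following lemma adapts a projection argument of \citet{ks2011}.

\begin{lemma}\label{lem:return}
If $0<|A|\le n/2$ and $|\partial A|\le C_1\psi|A|$, then at least $|A|/16$ vertices $u$ satisfy $P^t(u,u)\ge1/n+\eta/|A|$.
\end{lemma}

\begin{proof}
Let $\sigma=\mu\lambda/8$. Let $\Pi$ project on the span of the eigenvectors of $P$ that are orthogonal to the constants and have eigenvalue at least $1-\sigma$. Norms are Euclidean here. The vector $f=\one_A-|A|/n$ satisfies $\|f\|^2\ge|A|/2$ and
\[
\|f-\Pi f\|^2\le\frac{\langle f,(I-P)f\rangle}{\sigma}=\frac{|\partial A|}{2d\sigma}\le\frac{|A|}4.
\]
Hence $\|\Pi\one_A\|\ge\sqrt{|A|}/2$.

Let $A'$ be the set of $u\in A$ with $\|\Pi\one_u\|\ge1/(4\sqrt{|A|})$. By the triangle inequality, $\|\Pi\one_{A\setminus A'}\|\le\sqrt{|A|}/4$. Therefore $\sqrt{|A'|}\ge\|\Pi\one_{A'}\|\ge\sqrt{|A|}/4$. For $u\in A'$, since $P$ is positive semi-definite and $2\sigma t\le\mu\ln n$,
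\[
P^t(u,u)-1/n\ge(1-\sigma)^t\|\Pi\one_u\|^2\ge\frac{e^{-2\sigma t}}{16|A|}\ge\frac\eta{|A|}.\qedhere
\]
\end{proof}

\noindent\textbf{First phase.}
This is the connectivity test of \citet{gr2002}. For each power of two $k\le4/(c_1\epsilon)$, draw $O(\ln n/(\epsilon k))$ uniform vertices and explore up to $k$ vertices from each. Reject if this exhausts a component other than $V$.

Connected graphs always pass. In case (a) of Theorem~\ref{thm:structure}, at least half of the components have at most $2/(c_1\epsilon)$ vertices. For some $k$, the components with sizes in $(k/2,k]$ then cover a fraction $\Omega(\epsilon k/\ln n)$ of the vertices, and we reject with probability at least $0.9$. The cost is $\tO(1/\epsilon)$, which is $\tO(\sqrt{n/\epsilon})$.

\smallskip\noindent\textbf{Second phase.}
We run this phase only if $\psi>2/(dn)$, so that $\ln t=O(\ln n)$. Let $k_0=c_1\epsilon n/\psi$. For each power of two $k$ with $k_0\le k\le n$, set $\Delta=\eta/k$ and draw $\lceil100n/k\rceil$ uniform vertices $u$. For each of them, Corollary~\ref{cor:faw} provides unbiased estimates of $p=P^t(u,u)$ with variance at most $\delta p$, where $\delta=\eta^2/(200k)$. We reject if the median of $O(\ln n)$ independent estimates exceeds $1/n+\Delta/2$. If neither phase rejects, we accept.

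If $\lambda(G)\ge\lambda$, then $p\le1/n+n^{-3}\le1/n+\Delta/4\le2/k$. By Chebyshev's inequality, one estimate exceeds the threshold with probability at most $32\delta/(k\Delta^2)=0.16$.

If instead $p=1/n+x$ with $x\ge\Delta$, one estimate fails to exceed the threshold with probability at most
\[
\frac{4\delta(1/n+x)}{x^2}\le\frac{8\delta}{k\Delta^2}=0.04,
\]
where we used $1/n\le1/k$ and $\Delta\le1/k$. There are $O(n)$ medians, so with probability $0.99$ all those that fall in one of these two cases are on the correct side.

In case (b), take $k$ with $|A|\le k<2|A|$. By Lemma~\ref{lem:return}, a fraction at least $k/(32n)$ of the vertices has $x\ge\Delta$. We draw one of them with probability at least $0.95$. This proves correctness.

\smallskip\noindent\textbf{Cost.}
With the first choice of Corollary~\ref{cor:faw}, scale $k$ uses $\tO\big((n/k)\sqrt{tk}/\eta\big)$ expected queries. As $k\ge k_0$ and $t\psi=O(\ln n)$, this is
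\[
\tO\big(\eta^{-1}n\sqrt{t/k_0}\big)=\tO\big(n^\mu\sqrt{n/\epsilon}\big).
\]
With the second choice, the expected time is $\tO(\sqrt t)$ times this bound. Stopping and accepting at $20$ times the expected cost gives worst-case bounds, and adds at most $0.05$ to the error probability. \qed

\section{Detailed bipartiteness testing proof}\label{app:bipartite}

We prove Theorem~\ref{thm:bipartite}. The double cover has vertex set $V\times\{0,1\}$. Edges of $G$ flip the second coordinate and loops preserve it, so a query to the cover costs one query to $G$. Let $\widetilde P$ be its transition matrix, and let $p^s_y=\widetilde P^s(y,\cdot)$. For $u\in V$, define the signed vector $x^s_u$ and the overlap $o_s(u)$ by
\[
x^s_u(z)=p^s_{(u,0)}(z,0)-p^s_{(u,0)}(z,1),\qquad
o_s(u)=1-\|x^s_u\|_1=2\sum_z\min_{i\in\{0,1\}}p^s_{(u,0)}(z,i).
\]
Norms are unweighted in this appendix. We have $o_1=0$. Decomposing the walk on its last step and on its first step gives, respectively,
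\begin{equation}\label{eq:monotone}
o_{s+1}\ge o_s,\qquad o_{s+1}\ge Po_s.
\end{equation}
By symmetry of $\widetilde P$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:odd}
\widetilde P^{2s}\big((u,0),(u,1)\big)=2\sum_zp^s_{(u,0)}(z,0)\,p^s_{(u,0)}(z,1)\ge\frac{o_s(u)^2}{2n}.
\end{equation}

Entropy increments are a classical way to compare walks started from neighboring vertices \citep{bdky2015}. We need a version that is localized by a weight.

\begin{lemma}\label{lem:entropy}
Let $T\ge1$, and let $b_s:V\to[0,1]$ satisfy $b_{s+1}\ge b_s$ and $b_{s+1}\ge Pb_s$ for all $s\ge0$. Put $W=\|b_{T+1}\|_1$. There is $s\in\{0,\dots,T-1\}$ such that, with $a=b_{s+1}$,
\[
\sum_{uv\in E}\big\|a(u)^2x^s_u+a(v)^2x^s_v\big\|_1=O\big(W\sqrt{\ln n/T}\big).
\]
\end{lemma}

\begin{proof}
Let $H_s(u)\in[0,\ln(2n)]$ be the entropy of $p^s_{(u,0)}$, which is also that of $p^s_{(u,1)}$. As $p^{s+1}_{(u,0)}$ is a mixture of the distributions $p^s_y$,
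\[
D_s(u):=H_{s+1}(u)-PH_s(u)=\sum_y\widetilde P\big((u,0),y\big)\,\mathrm{KL}\big(p^s_y\,\big\|\,p^{s+1}_{(u,0)}\big).
\]
For an edge $uv$, the terms $y=(u,0)$ and $y=(v,1)$ have weights at least $1/2$ and $1/(2d)$. Pinsker's inequality then gives
\begin{equation}\label{eq:pinsker}
\|x^s_u+x^s_v\|_1^2\le\big\|p^s_{(u,0)}-p^s_{(v,1)}\big\|_1^2\le8(d+1)D_s(u).
\end{equation}
Since $H_0=0$ and $P$ is symmetric,
\[
\sum_{s=0}^{T-1}\langle b_{s+1},D_s\rangle=\langle b_T,H_T\rangle+\sum_{s=1}^{T-1}\langle b_s-Pb_{s+1},H_s\rangle.
\]
The function $b_s-Pb_{s+1}$ is at most $b_{s+2}-Pb_{s+1}$, which is nonnegative and sums to $\|b_{s+2}\|_1-\|b_{s+1}\|_1$. The right-hand side is therefore at most $2W\ln(2n)$.

Next, $h(z)=z-z^2/2$ is increasing on $[0,1]$, and $P^2\preceq P$. Hence
\[
\sum_uh(b_{s+1}(u))-\sum_uh(b_s(u))\ge\frac{\|b_s\|_2^2-\|Pb_s\|_2^2}{2}\ge\frac1{4d}\sum_{uv\in E}\big(b_s(u)-b_s(v)\big)^2.
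\]
The left-hand sides for $s=1,\dots,T$ add up to at most $W$. By Markov's inequality, some $s<T$ thus satisfies, with $a=b_{s+1}$,
\[
\langle a,D_s\rangle\le\frac{6W\ln(2n)}T,\qquad\sum_{uv\in E}\big(a(u)-a(v)\big)^2\le\frac{12dW}T.
\]
Finally, each term of the sum in the lemma is at most
\[
a(u)\|x^s_u+x^s_v\|_1+\big(a(u)+a(v)\big)\,|a(u)-a(v)|.
\]
We conclude by the Cauchy--Schwarz inequality, Equation~\eqref{eq:pinsker}, and $\sum_ua(u)^2\le\sum_ua(u)\le W$.
\end{proof}

\begin{lemma}\label{lem:distance}
Let $T^*$ be a power of two. Then $G$ can be made bipartite by deleting
\[
O\Big(n\sqrt{\ln n/T^*}+\sum_{T<T^*}\|o_{4T}\|_1\sqrt{\ln n/T}\Big)
\]
edges, where $T$ ranges over the powers of two.
\end{lemma}

\begin{proof}
For $T<T^*$, apply Lemma~\ref{lem:entropy} with $b_s=o_{s+2T}$. This is allowed by Equation~\eqref{eq:monotone}, and $W\le\|o_{4T}\|_1$. For $T=T^*$, apply it with $b_s\equiv1$. Call the outcomes $s_T$ and $a_T$. Let $\Phi_u$ be the concatenation of the vectors $a_T(u)^2x_u^{s_T}$ over all $T\le T^*$. Then $\sum_{uv\in E}\|\Phi_u+\Phi_v\|_1$ obeys the bound of the lemma.

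For a vertex $u$, let $T\le T^*$ be the largest power of two with $o_T(u)\le1/2$. It exists because $o_1=0$. Then $\|x^{s_T}_u\|_1\ge1/2$. Also $a_T(u)\ge1/2$, because either $T=T^*$ or $o_{2T}(u)>1/2$. Hence $\|\Phi_u\|_1\ge1/8$.

We round by correlated sampling \citep{kt2002}. Draw independent pairs $(i,\xi)$, where $i$ is a uniform coordinate and $\xi$ is uniform in $[0,1]$. Color $u$ by the sign of $\Phi_u(i)$ at the first pair with $\xi<|\Phi_u(i)|$.

For an edge $uv$, consider the first pair that colors one of its endpoints. The edge is properly colored if this pair colors both, with opposite signs. For a given $i$, the values of $\xi$ that color an endpoint without doing so have measure at most $|\Phi_u(i)+\Phi_v(i)|$. The edge is thus monochromatic with probability at most
\[
\frac{\|\Phi_u+\Phi_v\|_1}{\sum_i\max\{|\Phi_u(i)|,|\Phi_v(i)|\}}\le8\|\Phi_u+\Phi_v\|_1.
\]
Some coloring has at most the expected number of monochromatic edges, and we delete those.
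\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}]
Choose $T^*=\Theta(\ln n/\epsilon^2)$ so that the first term in Lemma~\ref{lem:distance} is at most $\epsilon dn/2$. Set $\omega_T=c_3\epsilon\sqrt T/\ln^{3/2}n$ for a small constant $c_3$.

The tester considers all powers of two $T<T^*$ and all $\gamma=2^{-j}\in[\omega_T,1]$. For each pair, it draws $O(\gamma\ln n/\omega_T)$ uniform vertices $u$. For each $u$, it applies Corollary~\ref{cor:faw} to the cover, with endpoints $(u,0)$ and $(u,1)$, length $8T$ and $\delta=\gamma^2/(32dn)$. It rejects if some estimate is positive.

If $G$ is bipartite, each estimate is nonnegative with mean zero, so the tester accepts.

If $G$ is $\epsilon$-far from bipartite, Lemma~\ref{lem:distance} gives a $T<T^*$ with $\|o_{4T}\|_1\ge2\omega_Tn$, as there are $O(\ln n)$ scales. Vertices with overlap below $\omega_T$ contribute at most half of this sum. So for one of the $O(\ln n)$ values of $\gamma$, a fraction $\Omega(\omega_T/(\gamma\ln n))$ of the vertices has $o_{4T}(u)>\gamma/2$. For such a vertex, Equation~\eqref{eq:odd} shows that the estimated kernel is at least $\gamma^2/(16dn)=2\delta$. By Chebyshev's inequality, its estimate is positive with probability at least $1/2$. The tester therefore rejects with probability at least $0.9$.

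Each pair $(T,\gamma)$ costs
\[
\tO\Big(\frac{\gamma}{\omega_T}\cdot\frac{\sqrt{Tn}}{\gamma}\Big)=\tO(\sqrt n/\epsilon)
\]
expected queries, and there are $O(\ln^2n)$ pairs. As before, we stop and accept at $20$ times the expected cost.
\end{proof}

\section{Detailed lower bound proof}\label{app:lower}

We prove Theorem~\ref{thm:lower}. We start from the random matchings used by \citet{gr2002} for a balanced cut, extend their bound to unbalanced cuts, and then make each edge expensive to find.

Let $N$ and $M$ be even with $2\le M\le N/2$, and put $\beta=M/N$. Under $\mathcal D_1$, the \emph{base graph} consists of three independent uniform perfect matchings on $N$ points. Under $\mathcal D_0$, we first draw a uniform set $U$ of $M$ points. The three matchings are then uniform among those with no edge leaving $U$. A base query returns the partner of a given point in a given matching.

\begin{lemma}\label{lem:base}
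There is $c_4>0$ such that, for any algorithm making $q\le c_4\sqrt{N/\beta}$ base queries, the transcripts under $\mathcal D_0$ and $\mathcal D_1$ are within total variation distance $0.1$.
\end{lemma}

\begin{proof}
We may take the algorithm to be deterministic. Note that $q\le c_4N$. A transcript is a graph with at most $q$ labeled edges and $v\le2q$ vertices. Its probability is the probability that the matchings contain these edges.

Let $\mathcal A$ be a set of components of the transcript, with $a\le40\beta q$ vertices and $e$ edges in total. Let $a'$ and $e'$ be the same counts for the other components. Write $(x)_j$ for falling factorials. The probability that $U$ contains exactly the vertices of $\mathcal A$ among those of the transcript is
\[
\frac{(M)_a(N-M)_{a'}}{(N)_v}\ge\beta^a(1-\beta)^{a'}\prod_{i<a}\Big(1-\frac iM\Big)\prod_{i<a'}\Big(1-\frac{4\beta i}N\Big).
\]
Here we used $(N)_v\le N^a(N)_{a'}$ and $(N-M-i)/(N-i)\ge(1-\beta)(1-4\beta i/N)$ for $i\le N/2$.

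A uniform perfect matching on $K$ points contains $j$ given disjoint edges with probability $\prod_{i<j}(K-2i-1)^{-1}$. Moreover, $(N-2i-1)/(N-M-2i-1)\ge1/(1-\beta)$. Given such a set $U$, the probability of the transcript is therefore at least
\[
\beta^{-e}(1-\beta)^{-e'}(1-2q/N)^e
\]
times its probability under $\mathcal D_1$.

Since $a\le40\beta q$ and $e\le3a/2$, the correction factors multiply to $1-O(\beta q^2/N)$, which is at least $0.95$ if $c_4$ is small. Each component has at most one more vertex than it has edges. Hence $\beta^{a-e}(1-\beta)^{a'-e'}$ is at least the probability of obtaining $\mathcal A$ when each component is selected independently with probability $\beta$.

By Markov's inequality, this random selection has $a\le40\beta q$ with probability at least $0.95$. Summing over $\mathcal A$ shows that every transcript is at least $0.9$ times as likely under $\mathcal D_0$ as under $\mathcal D_1$.
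\end{proof}

\noindent\textbf{Construction.}
Let $B$ be a large multiple of $6$. Replace each base point by a \emph{block}, which is a copy of a fixed cubic expander on $B$ vertices divided into three equal parts. In each part of each block, choose a uniform vertex, called a \emph{gate}. For each edge of the $j$-th matching, join the $j$-th gates of the two blocks through their fourth ports. The result is a simple graph $G$ on $n=BN$ vertices with degrees at most $4$.

Under $\mathcal D_1$, the base graph has spectral gap $\Omega(1)$ with probability at least $0.95$ when $N$ is large \citep{friedman2008}. We claim that then $\lambda(G)=\Omega(1/B)$. For a function $f$ on $V$, let $\mathcal E=\sum_{uv\in E}(f(u)-f(v))^2$, and let $f_x$ be the mean of $f$ on block $x$. Expansion of the blocks gives
\[
\sum_x\sum_{u\in x}(f(u)-f_x)^2=O(\mathcal E).
\]
Comparing each block mean with the values at its gates, we get that the sum of $(f_x-f_y)^2$ over the base edges is $O(\mathcal E)$. Expansion of the base graph then gives $\sum_x(f_x-\bar f)^2=O(\mathcal E)$, where $\bar f$ is the mean of $f$. Altogether $\sum_u(f(u)-\bar f)^2=O(B\mathcal E)$, which proves the claim.

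\smallskip\noindent\textbf{Finding gates.}
An algorithm that makes $T$ queries to $G$ can be simulated with one base query each time it hits a gate that it has not seen before. Given the past, an unseen gate is uniform among the unqueried vertices of its part. While fewer than half of these vertices have been queried, a query hits the gate with probability at most $6/B$. At most $6T/B$ parts ever get past that stage. The expected number of base queries is thus at most $12T/B$.

Stopping the simulation after $\lfloor1200T/B\rfloor$ base queries changes each acceptance probability by at most $0.01$. By Lemma~\ref{lem:base}, an algorithm whose acceptance probabilities under $\mathcal D_0$ and $\mathcal D_1$ differ by at least $0.2$ must have
\begin{equation}\label{eq:lower}
T=\Omega\big(B\sqrt{N/\beta}\big)=\Omega\big(\sqrt{nB/\beta}\big).
\end{equation}
An algorithm that is correct with probability $2/3$ on all the graphs of $\mathcal D_0$ and on the expanding graphs of $\mathcal D_1$ achieves a difference of at least $0.95\cdot2/3-1/3>0.2$.

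\smallskip\noindent\textbf{Proof of (i).}
Choose $B=\Theta(1/\lambda)$ so that the claim above gives $\lambda(G)\ge\lambda$, and let $M=2\lceil\epsilon N/\psi\rceil$. We have $\epsilon N/\psi\ge1/(B\lambda)=\Omega(1)$, so $\beta=\Theta(\epsilon/\psi)$. If $c'$ is small, then $B$ and $N$ are large and $M\le N/2$.

Under $\mathcal D_0$, a set of $\beta n\le n/2$ vertices has no outgoing edge. Reaching conductance $\psi$ then takes at least $\psi d\beta n\ge\epsilon dn$ insertions, so $G$ is $\epsilon$-far. Equation~\eqref{eq:lower} gives the bound.

\smallskip\noindent\textbf{Proof of (ii).}
Take $M=N/2$ and $t=\lceil CB\ln n\rceil$ for a large constant $C$. For the expanding graphs of $\mathcal D_1$, we have $P^t(u,u)\le1.1/n$. Under $\mathcal D_0$, the component of $u$ has at most $n/2$ vertices and $P$ is positive semi-definite, so $P^t(u,u)\ge2/n$. An estimate within $25\%$ separates the two cases. Equation~\eqref{eq:lower} gives $T=\Omega(\sqrt{nB})=\Omega(\sqrt{nt/\log n})$. \qed

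\end{document}
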